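\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\db}{\bar\partial}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Very ampleness of generalized theta divisors]{A nearly linear bound for very ampleness of generalized theta divisors}
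\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli space of semistable vector bundles of rank $r$ on a complex curve carries an ample theta line bundle. Esteves and Popa showed that its $m$-th power separates points and embeds the stable locus when $m\ge r^2+r$, which left open the behavior at the singular points. We prove that the $m$-th power is very ample on the whole moduli space when $m\ge r(11+6\log_2 r)$, for every curve and every degree. We also show that in degree $0$ the exponent must grow linearly with $r$ on every fixed curve. This determines the threshold for very ampleness in degree $0$ up to a logarithmic factor.

The method has parallels in the realization theory of noncommutative rational functions. We use the divisibility of ranks at a generic matrix point, and we expand theta functions about a singular point as noncommutative series with operator coefficients.
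\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\ge2$, and let $U(r,d)$ be the moduli space of semistable bundles of rank $r$ and degree $d$ on $C$. Like the Jacobian, it carries an ample theta line bundle $\Theta$. On the subvariety $SU(r,\Lambda)$ of bundles with determinant $\Lambda$, this bundle restricts to the ample generator $\cL$ of the Picard group \cite{DN}. For $r=1$, Lefschetz's theorem says that $\Theta^3$ is very ample. Finding the counterpart of this theorem in higher rank is a basic problem about generalized theta functions; we refer to \cite[Section 7]{Pop} for a survey.

Faltings \cite{Fal} showed that theta functions of large level have no common zeros. Effective versions followed, and Popa and Roth \cite{PR} proved that $\cL^m$ is globally generated on $SU(r,\cO)$ for $m\ge\lfloor r^2/4\rfloor$. Separation properties were studied by Esteves \cite{Est}. Esteves and Popa \cite{EP} then proved that $\Theta^m$ separates points and is very ample on the stable locus for $m\ge r^2+r$. If $r$ and $d$ are not coprime, this does not yet give an embedding, because the moduli space is in general singular along the strictly semistable locus. The tangent spaces there are governed by the generators of rings of matrix invariants \cite{Las}. They have been analyzed in rank $2$ \cite{vGI}. In arbitrary rank, general regularity arguments apply, but their bounds grow with the dimension $r^2(g-1)+1$.

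In this paper we give a bound for very ampleness that holds at all points, is independent of the genus, and is nearly linear in $r$.

\begin{thm}\label{t:main}
If $m\ge r(11+6\log_2r)$, then $\Theta^m$ is very ample on $U(r,d)$, and $\cL^m$ is very ample on $SU(r,\Lambda)$.
\end{thm}

\subsection{Main results and reader's guide}

Section \ref{s:prelim} fixes the notation and recalls standard facts about theta functions.

Section \ref{s:general} concerns maps from a general bundle to a fixed one. Its main statement is Proposition \ref{p:const}, which supplies the auxiliary bundles of level linear in $r$ that are used afterwards.

In Section \ref{s:test} we attach to a stable bundle of rank $\rho$ a \emph{test bundle} of level $O(\rho\log\rho)$ (Theorem \ref{t:test}). By Proposition \ref{p:sep}, test bundles distinguish it from all other stable bundles of rank at most $\rho$.

Theorem \ref{t:main} is proved in Section \ref{s:va}. In Section \ref{s:lower} we show that for large $r$ the bundle $\cL^m$ is not very ample on $SU(r,\cO)$ if $m\le r/(200g)$ (Theorem \ref{t:lower}). We do not know whether the logarithm in Theorem \ref{t:main} can be removed.

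\subsection{Differences with the earlier approaches}

The bounds in \cite{PR,EP} rest on dimension estimates for Quot schemes, which are quadratic in $r$. We replace them with two ideas that have counterparts in Vol\v{c}i\v{c}'s realization theory \cite{Vol}. The first is to work at a generic matrix point, where the relevant modules are free over a division algebra \cite[Theorem 5.5 and Corollary 6.3]{Vol}. The same phenomenon underlies the regularity lemma of \cite{IQS} and the linear bound of Derksen and Makam \cite{DM} for matrix pencils. For bundles it takes the form of Lemma \ref{l:weight}, which goes back to \cite{Ram,DN}. The second is to expand a function about a matrix point as a noncommutative series whose coefficients are themselves operators; see Subsection \ref{ss:exp}.

We also use the first-order argument of \cite{Fal} and Hecke modifications \cite{NR}. Separation by bundles that admit a unique map is the method of \cite{Est,EP}. The positivity argument at the end of Section \ref{s:va} was suggested by Razmyslov's work on trace identities \cite{Raz}.

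\section{Preliminaries}\label{s:prelim}

We write $K$ for the canonical bundle, $\hom=\dim\Hom$, and $\chi(E,F)=\chi(E^*\otimes F)$. Fix $\mu=d/r$ and let $r_0$ be its denominator. A bundle $F$ has \emph{level} $m$ if it has rank $mr_0$ and slope $\mu+g-1$. If $E$ has slope $\mu$, then $\chi(E,F)=0$, so
$$\hom(E,F)=\hom(F,E\otimes K)$$
by Serre duality. When this number is $0$ we say that $F$ is \emph{orthogonal} to $E$.

Fix a bundle $F_*$ of level $1$ and let $\Theta$ be the associated determinant line bundle on $U(r,d)$. Every $F$ of level $m$ with $\det F\cong(\det F_*)^m$ defines, up to a scalar, a section of $\Theta^m$ that vanishes precisely where $\Hom(E,F)\ne0$ \cite{DN}. We call these the \emph{theta sections}. By the seesaw principle, they can locally be chosen to depend holomorphically on $F$.

It is convenient to describe deformations by Dolbeault operators. A \emph{linear family} centered at $F$ consists of the holomorphic structures $F_\eta=(F,\db+\eta)$, where $\eta$ runs through a finite-dimensional subspace of $\Omega^{0,1}(\End F)$. It is \emph{complete} if this subspace maps onto $H^1(\End F)$. A complete family is versal at all points near its center. Since the stack of bundles of given rank and degree is irreducible, such a family contains general bundles arbitrarily near its center.

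Let
$$L(\eta)\colon\Omega^0(E^*\otimes F)\to\Omega^{0,1}(E^*\otimes F)$$
be the Dolbeault operator of $E^*\otimes F_\eta$. On Sobolev completions it is Fredholm of index $0$. Its cokernel is dual to $\Hom(F_\eta,E\otimes K)$ under the pairing $\langle\psi,\beta\rangle=\int_C\tr(\psi\beta)$. Choose an operator $P$ of finite rank such that $L(0)+P$ is invertible. Then
\begin{equation}\label{e:theta}
\theta_E(\eta)=\det\big(L(\eta)(L(\eta)+P)^{-1}\big)
\end{equation}
is a local equation of the canonical section of the determinant line bundle \cite{Qui}. The same holds if $E$ also varies. The germ $\theta_E$ is well defined up to a unit, and it is multiplicative under direct sums in $E$ and in $F$.

The \emph{multiplicity} of $\theta_E$ at $F$ is its order of vanishing in a complete family. It is at least $\hom(E,F)$. If $\Hom(E,F)=\C\phi\neq0$ and $\Hom(F,E\otimes K)=\C\psi$, then up to a nonzero scalar
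\begin{equation}\label{e:diff}
d\theta_E=\phi\psi\in H^0(\End F\otimes K)=H^1(\End F)^*.
\end{equation}

\section{General bundles}\label{s:general}

In this section we show that the maps from a general bundle $B$ to a fixed bundle generate a subbundle that is independent of $B$, provided its rank is small.

\subsection{Divisibility of ranks}

Fix a rank $n$ and a degree, both divisible by $m$. Let $Q$ be the usual open subset of a Quot scheme parametrizing the semistable bundles $B$ with these invariants \cite{LP}. It is smooth and irreducible, and it is acted on by a group $\GL_N$ whose center acts trivially. The Kodaira--Spencer map from the tangent space at $B$ to $H^1(\End B)$ is surjective, and its kernel is the tangent space to the orbit.

An equivariant vector bundle has \emph{weight} $w$ if a central element $c$ acts on it by $c^w$. We normalize the action so that the universal bundle has weight $1$. All equivariant bundles below are defined on a nonempty invariant open subset of $Q$, which we shrink when needed.

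\begin{lem}\label{l:weight}
If $V$ has weight $w$, then $m$ divides $w\rk V$.
\end{lem}

\begin{proof}
Since $Q$ is smooth, $\det V$ extends to an equivariant line bundle on $Q$, which has weight $w\rk V$ everywhere. At a point of the form $B_0^{\oplus m}$ the stabilizer contains a copy of $\GL_m$ whose scalar matrices form the center of $\GL_N$. This copy acts on the fiber by a power of the determinant.
\end{proof}

\begin{lem}\label{l:indep}
Let $U$ and $W$ both have weight $1$, or both have weight $-1$. Let $M\subseteq\Hom(U,W)$ be an equivariant subbundle of rank $k\ge1$ with $2k\le m$. Then in a general fiber, $\dim(M\xi_1+M\xi_2)=2k$ for general $\xi_1,\xi_2\in U$.
\end{lem}

\begin{proof}
For $j\in\{1,2\}$ let $n_j$ be the maximal dimension of $\sum_{i\le j}M\xi_i$. We may assume that it is attained in every fiber. In a fiber, consider the polynomial maps $\pi\colon U^j\to\bigwedge^{n_j}W$ such that
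\begin{equation}\label{e:plucker}
\pi(\xi)\wedge\alpha\xi_i=0\qquad\text{for all }\alpha\in M,\ i\le j.
\end{equation}
These are the maps whose general value lies on the line $\bigwedge^{n_j}(\sum_iM\xi_i)$. Hence they are the polynomial multiples of one map $\pi_j$ with coprime coordinates. It is unique up to a scalar, so it is homogeneous of the same degree $d_j$ in each argument. The conditions \eqref{e:plucker} are linear and equivariant. After shrinking, $d_j$ is therefore constant and $\pi_j$ spans an equivariant line subbundle of $(\Sym^{d_j}U^*)^{\otimes j}\otimes\bigwedge^{n_j}W$. Lemma \ref{l:weight} gives
\begin{equation}\label{e:cong}
n_j\equiv jd_j\pmod m.
\end{equation}

Every wedge product $\alpha_1\xi\wedge\cdots\wedge\alpha_{n_1}\xi$ is a multiple of $\pi_1$, and one of them is nonzero. Thus $d_1\le n_1\le k<m$, so $d_1=n_1$ and all these products are constant multiples of $\pi_1$. Fix a nonzero one. By Cramer's rule, for each $\alpha\in M$ we have $\alpha\xi=\sum_ic_i\alpha_i\xi$ with $c_i$ independent of $\xi$. Therefore $n_1=k$.

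It follows that there is a nonzero wedge product of $k$ vectors $\alpha\xi_1$ and $n_2-k$ vectors $\alpha\xi_2$, whence $d_2\le n_2-k$. If $n_2<2k$, then
$$0<2k-n_2\le n_2-2d_2\le n_2<m,$$
which contradicts \eqref{e:cong}.
\end{proof}

\subsection{The generated subbundle}

Let $E$ be any vector bundle. On the open subset of $Q$ where $\hom(B,E)$ is minimal, every $\phi\colon B\to E$ extends along every first-order deformation of $B$. That is, its product with every element of $H^1(\End B)$ vanishes in $\Ext^1(B,E)$. By Serre duality, a general $B$ thus satisfies
\begin{equation}\label{e:orth}
\psi\phi=0\qquad\text{for all }\phi\colon B\to E,\quad\psi\colon E\to B\otimes K.
\end{equation}
Let $I(B)\subseteq E$ be the saturation of the image of $\Hom(B,E)\otimes B\to E$, and let $k$ be its rank for general $B$.

\begin{prop}\label{p:const}
Assume $2\le2k\le m$. Then there is a subbundle $I\subseteq E$ such that for general $B$ we have $I(B)=I$ and $\Ext^1(B,I)=0$, and a general map $B\to E$ has generic rank $k$.
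\end{prop}

\begin{proof}
Put $S=\Hom(B,E)$. Choose $p_0\in C$ and an invariant open set $Q'\ne\emptyset$ on which $\dim S$ is constant, $\rk I(B)=k$, and $S\otimes B_{p_0}\to I(B)_{p_0}$ is surjective. Then $M=I(B)_{p_0}^*$ is a subbundle of $S^*\otimes B_{p_0}^*$. Lemma \ref{l:indep} for $M\subseteq\Hom(S,B_{p_0}^*)$ shows that a general $\phi\in S$ has rank $k$ at $p_0$. The same lemma for $M\subseteq\Hom(B_{p_0},S^*)$ shows that, after shrinking $Q'$, the map
$$S\to I(B)_p\oplus I(B)_p,\qquad\phi\mapsto(\phi(\xi_1),\phi(\xi_2))$$
is surjective for $p=p_0$ and general $\xi_1,\xi_2\in B_p$. It is then surjective for general $p$ as well. So for every $B\in Q'$ and a general pair $(p,\xi)$ with $\xi\in B_p$, the maps $\phi$ with $\phi(\xi)=0$ generate $I(B)$ generically.

Let $I$ be one of the subbundles $I(B)$ with $B\in Q'$, and set
$$Z=\{B\in Q'\colon I(B)=I\}=\{B\in Q'\colon\hom(B,I)\ge\dim S\}.$$
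This is a closed invariant subset of $Q'$. Give it the reduced structure and let $B$ be a smooth point of it. Take a general $(p,\xi)$, a local coordinate $z$ at $p$, and the bundle $B^+\supset B$ obtained by allowing the pole $\xi/z$. The maps with $\phi(\xi)=0$ extend to $B^+$. Hence every subsheaf $B'\subset B^+$ of colength one that is near $B$ satisfies $I(B')\supseteq I$, and so lies in $Z$.

The Kodaira--Spencer classes of these deformations are the principal parts $(\xi\otimes\lambda)/z$ with $\lambda\in B_p^*$. A section of $\End B\otimes K$ that annihilates all of them kills $\xi$ for general $(p,\xi)$, so it is zero. Thus these classes span $H^1(\End B)$. Therefore $\dim Z=\dim Q$ and $Z=Q'$.

Finally, apply \eqref{e:orth} to $I$. Since the maps $B\to I$ generate $I$ generically, we get $\Hom(I,B\otimes K)=0$.
\end{proof}

\begin{cor}\label{c:orth}
Let $E$ be semistable of slope $\mu$ and rank $\rho$.
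\begin{enumerate}[\rm(1)]
\item A general bundle $F$ of level $m\ge\rho$ is orthogonal to $E$.
\item Assume that $E$ is stable and has colength one in a vector bundle $E^+$. If $F$ is general of level $2\rho$, then a general map $F\to E^+\otimes K$ is generically surjective.
\end{enumerate}
\end{cor}

\begin{proof}
Put $B=F\otimes K^{-1}$, so that $\chi(B,E)=0$.

(1) Otherwise $\Hom(B,E)$ and $\Hom(B^*,E^*\otimes K)$ are both nonzero. By \eqref{e:orth}, the ranks of the subbundles they generate add up to at most $\rho$. After replacing $(B,E)$ with $(B^*,E^*\otimes K)$ if necessary, we have $2k\le m$. Proposition \ref{p:const} then gives $\chi(B,I)=\hom(B,E)>0$, contrary to semistability.

(2) We have $\hom(B,E^+)\ge\chi(B,E^+)=\rk B$. Proposition \ref{p:const} gives $I\subseteq E^+$ with $\chi(B,I)\ge\rk B$. Then $\chi(B,I\cap E)\ge0$, so $\rk I=\rho$ by stability.
\end{proof}

\begin{rem}\label{r:det}
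Given finitely many semistable bundles of slope $\mu$ and rank at most $r$, there is a bundle orthogonal to all of them with any prescribed level $m\ge2r$ and any determinant of the appropriate degree. Indeed, in each level at least $r$, the determinants of such bundles fill a dense open subset of a component of the Picard variety. Hence a direct sum of two of them will do.
\end{rem}

\section{Test bundles}\label{s:test}

Throughout this section $E$ is stable of slope $\mu$ and rank $\rho$. We construct smooth points of the divisor $\theta_E=0$ at which the differential \eqref{e:diff} has image $E\otimes K$.

\begin{defn}
A bundle $F$ of some level is a \emph{test bundle} for $E$ if $\Hom(E,F)$ is spanned by a fiberwise injective map $\phi$, and $\Hom(F,E\otimes K)$ is spanned by a surjective map $\psi$.
\end{defn}

\subsection{Existence}

We first improve the maps $\phi$ and $\psi$, and then we lower the multiplicity.

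\begin{lem}\label{l:clean}
Let $F$ be a bundle of some level with $\Hom(E,F)\ne0$. There are a bundle $G$ of level $6\rho$ orthogonal to $E$, and a bundle $\tilde F$ occurring arbitrarily near $F\oplus G$, such that $\hom(E,\tilde F)=\hom(E,F)$, some map $E\to\tilde F$ is fiberwise injective, and some map $\tilde F\to E\otimes K$ is surjective.
\end{lem}

\begin{proof}
Fix a nonzero $\psi\colon F\to E\otimes K$. Let $F'$ be orthogonal to $E$, let $z$ be a coordinate at $q\in C$, and let $H\in\Hom(F'_q,F_q)$. The principal part $H/z$ defines an extension
$$0\to F\to F_H\to F'\to0$$
that is split away from $q$. By orthogonality, $\hom(E,F_H)=\hom(E,F)$ and $\psi$ extends uniquely to $F_H$. Away from $q$ the extension is $(\psi,\psi')$, where $\psi'\colon F'\to E\otimes K(q)$ is, up to sign, the unique map with principal part $\psi_qH/z$. We use this construction twice.

First choose $q$ and $u\in F_q$ with $\psi(u)\ne0$. Let $E^+\otimes K$ be obtained from $E\otimes K$ by allowing the pole $\psi(u)/z$. Take $F'$ general of level $2\rho$ and $H=u\otimes\lambda$. As $\lambda$ varies, $\psi'$ runs through $\Hom(F',E^+\otimes K)$. By Corollary \ref{c:orth}(2) we can make the extended map generically surjective.

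Now assume that $\psi$ is surjective outside a finite set $\Sigma$, and take $F'$ general of level $\rho$. For $y\in\Sigma$, the space $\Hom(F',E\otimes K(q-y))$ vanishes when $q=y$, and hence for general $q$. Choose such a $q\notin\Sigma$. As $H$ varies, $\psi'$ runs through $\Hom(F',E\otimes K(q))$. By counting dimensions, evaluation at each $y\in\Sigma$ maps this space isomorphically onto the space of all linear maps between the fibers. Since $\rk F'\ge\rho$, a general $\psi'$ is surjective on $\Sigma$. The extended map is then surjective everywhere.

Finally, apply the same two steps to the transpose $F^*\otimes K\to E^*\otimes K$ of a nonzero map $E\to F$, where $F$ now denotes the bundle just obtained. The resulting $\tilde F$ receives a fiberwise injective map from $E$. It surjects onto $F$, and hence onto $E\otimes K$. Let $G$ be the direct sum of the four auxiliary bundles. The iterated extension $\tilde F$ degenerates to the direct sum of $G$ and the original bundle $F$.
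\end{proof}

\begin{lem}\label{l:half}
If $\theta_E$ has finite multiplicity $k\ge2$ at a bundle $F$ of level $m$, then it has multiplicity between $1$ and $k/2$ at some bundle of level $m+6\rho$.
\end{lem}

\begin{proof}
Take $G$ and $\tilde F$ from Lemma \ref{l:clean}. The multiplicity at $F\oplus G$ is positive and at most $k$. In a complete family centered there, factor the germ as $\theta_E=\prod_jf_j^{k_j}$ with distinct irreducible $f_j$. If some $k_j\le k/2$, then a general point of $f_j=0$ is as required. Otherwise there is only one factor, it has multiplicity one, and its exponent is at least $2$. We show that this is impossible.

In that case, near $\tilde F$ the divisor of $\theta_E$ is a nonreduced multiple of a smooth hypersurface. Let $\omega\in H^0(\End\tilde F\otimes K)$ be a nonzero conormal vector to this hypersurface at $\tilde F$. Let $\phi\colon E\to\tilde F$ be fiberwise injective and let $\psi\colon\tilde F\to E\otimes K$ be surjective. If $\eta\in\Omega^{0,1}(\End\tilde F)$ satisfies $\eta\phi=0$, then $\phi$ stays holomorphic for $\db+t\eta$. Hence $\int_C\tr(\omega\eta)=0$ for all such $\eta$, which means that $\omega$ takes values in $\phi(E)\otimes K$. In the same way, the forms with $\psi\eta=0$ show that $\omega$ vanishes on $\ker\psi$. Since $E$ is simple, $\omega$ is a scalar multiple of $\phi\psi$.

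This holds for a fixed $\psi$ and all $\phi$ in a nonempty open subset of $\Hom(E,\tilde F)$. Therefore $\hom(E,\tilde F)=1$. But then $d\theta_E\ne0$ by \eqref{e:diff}, a contradiction.
\end{proof}

\begin{thm}\label{t:test}
There is a test bundle for $E$ of level between $\rho$ and $\rho(8+6\log_2\rho)$.
\end{thm}

\begin{proof}
Let $F$ be orthogonal to $E$ of level $2\rho$, and let $F^+\supset F$ be a bundle with $F^+/F\cong\cO_p$. Then $\hom(E,F^+)=\rho$ and $\Ext^1(E,F^+)=0$. Each nonzero $\lambda\in(F^+_p)^*$ defines a subsheaf of colength one in $F^+$. On this family $\theta_E$ is the determinant of
$$\Hom(E,F^+)\to E_p^*,\qquad\phi\mapsto\lambda\phi_p.$$
It is a nonzero form of degree $\rho$ in at least two variables. Hence $\theta_E$ has multiplicity between $1$ and $\rho$ at some bundle of level $2\rho$. After at most $\log_2\rho$ applications of Lemma \ref{l:half} we reach a bundle $F$ of multiplicity one. Then $\hom(E,F)=1$, and Lemma \ref{l:clean} produces a test bundle.
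\end{proof}

\subsection{Separation of stable bundles}

The next result needs some care, because the theta divisor of a second bundle might contain a component of $\theta_E=0$ with high multiplicity.

\begin{prop}\label{p:sep}
Given finitely many stable bundles $E'\not\cong E$ of slope $\mu$ and rank at most $\rho$, the test bundle in Theorem \ref{t:test} can be chosen orthogonal to all of them.
\end{prop}

\begin{proof}
Take a complete family centered at a test bundle and put $f=\theta_E$. Near the center, $f=0$ is a smooth hypersurface consisting of test bundles. It suffices to show that no $\theta_{E'}$ vanishes identically on it. Suppose one does. By Corollary \ref{c:orth}(1), it does not vanish on the whole family.

Let $L'$ be the Dolbeault operator for $E'$. By a Schur complement, it is holomorphically equivalent to the direct sum of an invertible operator and a finite square matrix. Near a general point of $f=0$, this matrix has a Smith form whose diagonal entries are powers of $f$. Move the center to such a point $F$, and write $df=\phi\psi$ there. Some diagonal entry is $f^\nu$ with $\nu\ge1$. So there are sections $\phi'$ and $\psi'$, depending holomorphically on the parameter, such that
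$$L'\phi'\equiv0,\qquad\langle\psi',L'(\cdot)\rangle\equiv0\pmod{f^\nu},\qquad\langle\psi',L'\phi'\rangle=f^\nu.$$
Differentiating the last equation in a direction $\zeta$ of the family gives
\begin{equation}\label{e:smith}
\langle\psi',\zeta\phi'\rangle\equiv\nu f^{\nu-1}\partial_\zeta f\pmod{f^\nu}.
\end{equation}

Restrict to a line on which $f=t+O(t^2)$, and then to $R=\C[t]/(t^\nu)$. We obtain a deformation $\cF$ of $F$ over $R$ and holomorphic $R$-linear maps
$$\phi'\colon E'\otimes R\to\cF,\qquad\psi'\colon\cF\to E'\otimes K\otimes R.$$
We claim that
\begin{equation}\label{e:prod}
\phi'\psi'=\nu t^{\nu-1}\phi\psi.
\end{equation}
Otherwise the lowest coefficient in $t$ of the difference is a nonzero element of $H^0(\End F\otimes K)$. By \eqref{e:smith} it annihilates every $\zeta$, which is impossible in a complete family.

Let $J$ be the image of $\psi'$. By \eqref{e:prod}, the map $\phi'$ induces a surjection $J/tJ\to E\otimes K$. Over the function field of $C$, the module $J$ is a submodule of a free $\C(C)[t]/(t^\nu)$-module of rank at most $\rho$, so it has at most $\rho$ generators. Hence $\rk(J/tJ)\le\rho$, and the kernel of this surjection is torsion.

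On the other hand, let $j$ be maximal with $J\subseteq E'\otimes K\otimes t^jR$. The coefficient of $t^j$ defines a nonzero map $J/tJ\to E'\otimes K$. It kills torsion, so it factors through $E\otimes K$. Thus $\Hom(E,E')\ne0$, a contradiction.
\end{proof}

\section{Very ampleness}\label{s:va}

In this section we prove Theorem \ref{t:main}. Fix $m\ge r(11+6\log_2r)$ and put
$$m'=m-2r\ge r+r(8+6\log_2r).$$
By Remark \ref{r:det}, the theta sections of $\Theta^m$ define a morphism $\vartheta$ from $U(r,d)$ to a projective space. Since $U(r,d)$ is projective, it suffices to show that $\vartheta$ is injective on points and on Zariski tangent spaces. The statement for $SU(r,\Lambda)$ then follows by restriction.

\begin{rem}\label{r:comp}
The condition on determinants may be ignored in level $m'$. Let $F_\eta$ be a linear family of this level. By Remark \ref{r:det}, there is a bundle $F'$ of level $2r$, orthogonal to the bundles under consideration, with $\det(F\oplus F')\cong(\det F_*)^m$. Deform $F'$ by the scalar form $-\tr(\eta)/\rk F'$. The direct sum of the two families has constant determinant, and its second summand contributes only a unit to \eqref{e:theta}.
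\end{rem}

\subsection{Separation of points}

\begin{prop}
The morphism $\vartheta$ is injective.
\end{prop}

\begin{proof}
Suppose that polystable bundles $E\not\cong E'$ have the same image. By Remark \ref{r:comp}, $\theta_E$ and $\theta_{E'}$ agree up to a unit in every complete family of level $m'$. These germs are nonzero by Corollary \ref{c:orth}(1). We may therefore cancel common summands and assume that $E$ and $E'$ have none.

Among the stable summands of $E\oplus E'$ choose one of maximal rank, say a summand $E_1$ of $E$. By Proposition \ref{p:sep} there is a test bundle for $E_1$ of level at most $m'-r$ that is orthogonal to $E'$. Add a general bundle to reach level $m'$. At the resulting point $\theta_E$ vanishes and $\theta_{E'}$ does not, a contradiction.
\end{proof}

\subsection{Expansion about a polystable point}\label{ss:exp}

Let $E=\bigoplus_{i=1}^kE_i\otimes\C^{e_i}$, where the $E_i$ are pairwise nonisomorphic stable bundles of slope $\mu$ and ranks $\rho_1\ge\cdots\ge\rho_k$. Form the quiver with vertices $1,\dots,k$ whose arrows $a\colon i\to j$ index forms $\alpha_a\in\Omega^{0,1}(E_i^*\otimes E_j)$ representing a basis of $\Ext^1(E_i,E_j)$. Let $N$ be the space of tuples $A=(A_a)$ with $A_a\in\C^{e_i\times e_j}$, and let $\Gamma=\prod_i\GL_{e_i}$. The holomorphic structures
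$$E_A=\Big(E,\ \db+\sum_a\alpha_a\otimes A_a^{T}\Big)$$
form the Kuranishi family of $E$. It identifies the germ of $N/\!\!/\Gamma$ at $0$ with the germ of $U(r,d)$ at $E$; cf.\ \cite{Las}.

For a closed path $w=a_1\cdots a_n$ of length $|w|=n\ge1$ write $A^w=A_{a_1}\cdots A_{a_n}$. Let $d_i(w)$ be the number of its arrows that start at $i$. The functions $\tr A^w$ generate the finitely generated graded algebra $\C[N]^\Gamma$ \cite{LBP}. Hence a tangent vector $v$ at $E$ is determined by the numbers
$$c_w=\frac{v(\tr A^w)}{|w|},$$
and only finitely many of them are nonzero.

Given a bundle $F$, let $L_i$ be the Dolbeault operator of $E_i^*\otimes F$, and put $R_a\phi=\phi\alpha_a$. The Dolbeault operator of $E_A^*\otimes F$ is the linear pencil
$$L(A)=\bigoplus_iL_i\otimes I_{e_i}-\sum_aR_a\otimes A_a.$$
For a tuple $G$ of operators $G_i\colon\Omega^{0,1}(E_i^*\otimes F)\to\Omega^0(E_i^*\otimes F)$ we write
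$$G^w=G_{i_1}R_{a_1}\cdots G_{i_n}R_{a_n},$$
where $a_l$ starts at $i_l$.

Now let $F$ vary in a linear family. Define $\theta(A,\eta)$ as in \eqref{e:theta}, with $P=\bigoplus_iP_i\otimes I_{e_i}$. It is $\Gamma$-invariant. Where $\theta(0,\eta)\ne0$, put $S=(L_i^{-1})_i$ and $T=((L_i+P_i)^{-1})_i$. We have
$$\frac{d}{ds}\log\theta(sA,\eta)=-\tr\Big(\big(L(sA)^{-1}-(L(sA)+P)^{-1}\big)\sum_aR_a\otimes A_a\Big),$$
where the operator under the trace has finite rank. Expanding both inverses and integrating yields the series
$$\log\frac{\theta(A,\eta)}{\theta(0,\eta)}=-\sum_w\frac{\tr A^w}{|w|}\tr(S^w-T^w).$$
Applying $v$ we obtain
\begin{equation}\label{e:tau}
\tau(\eta):=\frac{v(\theta(\cdot,\eta))}{\theta(0,\eta)}=-\sum_wc_w\tr(S^w-T^w).
\end{equation}

\subsection{Separation of tangent vectors}

We recover the numbers $c_w$ from the poles of \eqref{e:tau}, treating the summands of $E$ one at a time in order of decreasing rank.

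\begin{prop}
The differential of $\vartheta$ is injective at every point.
\end{prop}

\begin{proof}
Suppose $v\ne0$ is in the kernel of the differential at $E$. In a local trivialization of $\Theta^m$ there is then a constant $c$ with $v(s)=c\,s(E)$ for all theta sections $s$. Multiplying $\theta$ by an invariant unit changes $\tau$ by a holomorphic function. So Remark \ref{r:comp} shows that
\begin{equation}\label{e:hol}
\tau\text{ is holomorphic near the center of every complete family of level }m'.
\end{equation}
A vertex that lies on no path $w$ with $c_w\ne0$ does not enter the right-hand side of \eqref{e:tau}. We discard all such vertices, together with the corresponding summands of $E$. Then \eqref{e:hol} still holds, and $\sum_ie_i\rho_i\le r$.

Let $(d_1,\dots,d_k)$ be the lexicographically largest of the vectors $(d_1(w),\dots,d_k(w))$ with $c_w\ne0$. Note that $d_1\ge1$. Put
$$\cW_i=\{w\colon c_w\ne0,\ d_l(w)=d_l\text{ for all }l\le i\}.$$

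\smallskip\noindent\emph{Step 1: a chain of affine spaces.}
By Proposition \ref{p:sep}, choose for each $i$ a test bundle $F_i$ for $E_i$ that is orthogonal to $E_j$ for all $j>i$. Let
$$F=\bigoplus_iF_i^{\oplus e_i}\oplus F_0,$$
where $F_0$ is chosen so that $F$ has level $m'$. By Theorem \ref{t:test}, $F_0$ has level at least $r$. The maps belonging to the test bundles combine into a fiberwise injective map $\phi\colon E\to F$ and a surjective map $\psi^0\colon F\to E\otimes K$.

Let $\pi$ be a smooth left inverse of $\phi$. Take any $\Phi\in\Hom(E,E\otimes K)$ sufficiently close to $\Phi^0=\psi^0\phi$, and set
$$\psi=\psi^0+(\Phi-\Phi^0)\pi.$$
This is a smooth surjective map with $\psi\phi=\Phi$. Denote the components of $\phi$ and $\psi$ by $\phi_{i\kappa}$ and $\psi_{i\kappa}$, where $1\le\kappa\le e_i$. Let $\phi_{\le i}$ and $\psi_{\le i}$ consist of the components whose first index is at most $i$.

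Let $\cY_i$ be the affine space of holomorphic structures on the smooth bundle $F$ for which $\phi_{\le i}$ and $\psi_{\le i}$ are holomorphic. Let $\cY_i'\subseteq\cY_i$ consist of the structures orthogonal to $E_j$ for all $j>i$. Let $\cY_i''\subseteq\cY_i'$ consist of those which also satisfy $\hom(E_i,F)=e_i$.

We claim that $\cY_i''\ne\emptyset$ for $1\le i\le k$. Keep the given structure on $\bigoplus_{l\le i}F_l^{\oplus e_l}$, and put a general structure on the sum of the remaining summands. By Corollary \ref{c:orth}(1), the resulting structure $\db_i$ is orthogonal to $E_j$ for $j>i$ and has $\hom(E_i,F)=e_i$. The maps $\phi_{\le i}$ and $\psi^0_{\le i}$ are holomorphic for it. Let $\sigma_i$ be the right inverse of $\psi_{\le i}$ determined by a fixed Hermitian metric, and put $\eta=\sigma_i\,\db_i\psi_{\le i}$. Then $\psi_{\le i}$ is holomorphic for $\db_i+\eta$. So is $\phi_{\le i}$, because
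$$\eta\,\phi_{\le i}=\sigma_i\,\db(\psi_{\le i}\phi_{\le i})=0.$$
Since $\eta\to0$ as $\Phi\to\Phi^0$, the claim follows by semicontinuity.

\smallskip\noindent\emph{Step 2: successive residues.}
Define operators of finite rank by
$$\Pi_i=\sum_\kappa\phi_{i\kappa}\langle\psi_{i\kappa},\cdot\,\rangle.$$
On $\cY_i'$ consider the function
$$\tau_i=\sum_{w\in\cW_i}c_w\tr G^w,\qquad G=(\Pi_1,\dots,\Pi_i,L_{i+1}^{-1},\dots,L_k^{-1}).$$
The traces make sense because $d_1\ge1$. We prove by induction on $i$ that $\tau_i=0$. It is enough to do so on $\cY_i''$. Indeed, a complex line in $\cY_i$ through a point of $\cY_i''$ lies in $\cY_i''$ apart from a discrete set, and $\tau_i$ is continuous on $\cY_i'$.

Let $\sigma$ be a smooth right inverse of $\psi$, and let $p_i$ be the projection of $E$ onto $E_i\otimes\C^{e_i}$. Choose $\varpi\in\Omega^{0,1}(K)$ with integral $1$ and put
$$\zeta_i=\rho_i^{-1}\,\sigma\,(p_i\otimes\varpi)\,\pi\in\Omega^{0,1}(\End F).$$
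Then $\zeta_i\phi_{l\kappa}=0$ and $\psi_{l\kappa}\zeta_i=0$ for $l\ne i$, while $\langle\psi_{i\kappa},\zeta_i\phi_{i\kappa'}\rangle=\delta_{\kappa\kappa'}$.

Take a point of $\cY_i''$ and add $t\zeta_i$ to it. At $t=0$ the $\phi_{i\kappa}$ form a basis of the kernel of $L_i$, and the $\psi_{i\kappa}$ form a basis of the dual of its cokernel. Hence $L_i$ is invertible for small $t\ne0$, and
$$L_i^{-1}=t^{-1}\Pi_i+O(1).$$
The operators $L_j^{-1}$ with $j>i$ are holomorphic at $t=0$.

If $i=1$, then \eqref{e:tau} and the maximality of $d_1$ give $\tau_1=-\lim_{t\to0}t^{d_1}\tau$. This is $0$ by \eqref{e:hol}, since the line lies in a complete family. If $i>1$, then the line lies in $\cY_{i-1}$, and in $\cY_{i-1}'$ for small $t\ne0$. All $w\in\cW_{i-1}$ satisfy $d_i(w)\le d_i$, so $\tau_i=\lim_{t\to0}t^{d_i}\tau_{i-1}=0$.

\smallskip\noindent\emph{Step 3: positivity.}
For $i=k$ we have obtained
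\begin{equation}\label{e:final}
\sum_{w\in\cW_k}c_w\tr X^w=0,
\end{equation}
where $X\in N$ is given by
$$(X_a)_{\kappa\kappa'}=\int_C\tr(\psi_{i\kappa}\phi_{j\kappa'}\alpha_a)\qquad\text{for }a\colon i\to j.$$
The maps $\psi_{i\kappa}\phi_{j\kappa'}$ are the components of $\Phi$. By Serre duality, $\Phi\mapsto X$ is a linear isomorphism from $\Hom(E,E\otimes K)$ to $N$. Thus \eqref{e:final} holds on a nonempty open subset of $N$, so it is an identity in $\C[N]^\Gamma$. The polynomials $\tr X^w$ have real coefficients, so the identity remains true with $\overline{c_w}$ in place of $c_w$. Applying $v$ to it gives
$$\sum_{w\in\cW_k}|w|\,|c_w|^2=0.$$
This is absurd because $\cW_k\ne\emptyset$.
\end{proof}

This completes the proof of Theorem \ref{t:main}.

\begin{rem}
The logarithm enters only through the iteration of Lemma \ref{l:half}. If every stable $E$ of rank $\rho$ admitted a bundle $F$ of level $O(\rho)$ with $\hom(E,F)=1$, the same proof would give a linear bound.
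\end{rem}

\section{A lower bound}\label{s:lower}

We finish by showing that the singular points force the exponent to grow linearly with the rank.

\begin{thm}\label{t:lower}
There is an absolute constant $r_1$ such that $\cL^m$ is not very ample on $SU(r,\cO)$ whenever $r\ge r_1$ and $1\le m\le r/(200g)$.
\end{thm}

\begin{proof}
The Verlinde formula (see \cite[Section 5]{Pop}) reads
$$h^0(\cL^m)=\Big(\frac r{r+m}\Big)^g\sum_S\prod_{s\in S,\,t\notin S}\Big|2\sin\frac{\pi(s-t)}{r+m}\Big|^{g-1},$$
where $S$ runs through the $m$-element subsets of $\{1,\dots,r+m\}$. Hence
\begin{equation}\label{e:ver}
\log_2h^0(\cL^m)\le r+m+rm(g-1)\le2r+r^2/200.
\end{equation}
We compare this with the dimension of the tangent space at $\cO^{\oplus r}$. The local model there is the quotient of the space of $g$-tuples of traceless $r\times r$ matrices by conjugation. Dropping the trace condition only adds $g$ free generators of degree one, and the invariant ring of two matrices is a graded retract of that of $g$ matrices. So for every $n\ge2$, the tangent dimension is at least the number $b_n$ of minimal generators of degree $n$ for the invariants of two $r\times r$ matrices.

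This ring is generated by the traces of cyclic words, of which there are at least $2^n/n$ in degree $n$. By the theorem of Procesi and Razmyslov \cite{Pro,Raz}, the ideal of relations is generated by the values of the fundamental trace identity on $r+1$ nonempty words, and this identity is symmetric in its arguments. Therefore $b_n\ge2^n/n-p_n$, where $p_n$ counts the multisets of $r+1$ nonempty words in two letters with total length $n$.

For $\varepsilon>0$, $x=e^{-\varepsilon}/2$ and $y=3/2$, the generating function of such multisets gives
$$p_n\le x^{-n}y^{-r}\prod_{l\ge1}(1-yx^l)^{-2^l}\le2^n\exp\big(\varepsilon n+3/\varepsilon-r\log(3/2)\big).$$
Here we used $-\log(1-u)\le2u$ for $0\le u\le3/4$. Take $n=\lfloor r^2/100\rfloor$ and $\varepsilon=\sqrt{3/n}$. Then $p_n\le2^ne^{-r/20}$, so $b_n\ge2^n/(2n)$ for large $r$. By \eqref{e:ver} this exceeds $h^0(\cL^m)$ once $r$ is larger than an absolute constant.
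\end{proof}

\end{document}
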